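\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ind}{\mathrm{ind}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Eigenvalue estimates for $N$-body operators]{Lieb--Thirring and Cwikel--Lieb--Rozenblum inequalities for $N$-body Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

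\begin{document}

\begin{abstract}
We estimate the number and the moments of the eigenvalues of a translation invariant $N$-body Hamiltonian below its lowest threshold by integrals of the pair potentials. The constants do not depend on the potentials, and the bounds have the semiclassical order. They lead to Weyl asymptotics for all Riesz means of the bound states.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Lieb--Thirring inequalities} control the negative spectrum of a Schr\"odinger operator on $L_2(\R^d)$ by an integral of its potential:
\begin{equation}\label{one_body}
    \Tr(-\Delta+V)_-^p\leq C_{p,d}\int_{\R^d}V_-^{\frac d2+p}.
\end{equation}
They were proved in \cite{LT} for $p>\frac12$ if $d=1$ and for $p>0$ if $d\geq2.$ For $p=0$ the left hand side is the number of negative eigenvalues. In that case \eqref{one_body} holds for $d\geq3,$ and is due to Cwikel \cite{Cwikel}, Lieb \cite{Lieb} and Rozenblum \cite{Rozenblum}.

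One may read \eqref{one_body} as a statement about the relative motion of two particles. For $N$ particles in $\R^d$ with masses $m_1,\ldots,m_N,$ the corresponding operator is
\[
    H=-\sum_{i=1}^N\frac{1}{2m_i}\Delta_{x_i}+V(x),\qquad V(x)=\sum_{i<j}V_{ij}(x_i-x_j),
\]
with the centre of mass removed. It acts on functions on a Euclidean space $X$ of dimension $n=d(N-1).$ We allow identical particles to be bosons or fermions. Let $\Sigma_k$ be the least energy at which the system can be split into $k$ or more non-interacting clusters, so that
\[
    \Sigma_2\leq\Sigma_3\leq\cdots\leq\Sigma_N=0,\qquad \Sigma_{N+1}:=+\infty.
\]
For potentials vanishing at infinity, $\Sigma_2$ is the bottom of the essential spectrum by the HVZ theorem \cite{HS,Simon}. The bound states are counted by
\[
    \Nc(E)=\Tr\,\one_{(-\infty,E)}(H),\quad E\leq\Sigma_2.
\]

The problem considered here is to find the $N$-body form of \eqref{one_body}. For $N\geq3$ nothing is gained by applying \eqref{one_body} on $X,$ since each pair potential is constant along a subspace of $X$ and the integral diverges. The threshold $\Sigma_2$ depends on the potentials and is not explicit. There is also the Efimov effect: three particles in $\R^3$ with bounded, rapidly decaying potentials can have infinitely many bound states \cite{Yafaev,Sobolev}.

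Put $q=\frac d2$ if $d\geq3,$ and fix any $q>1$ if $d\leq2.$ We assume throughout that the $V_{ij}$ are real and locally integrable on $\R^d\setminus\{0\},$ and that there is an even function $W\geq0$ with
\begin{equation}\label{assumption}
    V_{ij}\geq-W\ \text{ for all }i<j,\qquad \int_{\{W>t\}}W^q<\infty\ \text{ for all }t>0.
\end{equation}
The Lennard-Jones potential $|z|^{-12}-|z|^{-6}$ is an example, and so are the Coulomb and Yukawa potentials on $\R^3.$ Precise definitions of $H$ and $\Sigma_k$ are given in Section \ref{notation_section}.

Our main estimate is a product of $N-1$ integrals over $\R^d,$ one for each threshold.

\begin{theorem}\label{main_theorem}
Let $N\geq2.$ There are constants $C,c>0,$ depending only on $d,$ $q,$ $N$ and the masses, such that for all potentials satisfying \eqref{assumption} and all $E<\Sigma_2$ the following hold.
\begin{enumerate}[{\rm (i)}]
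\item\label{main_a} If $d\geq3,$ then
\[
    \Nc(E)\leq C\prod_{k=2}^N\int_{\{W>c(\Sigma_k-E)\}}W^{\frac d2}\Big(1+\log_+\frac{W}{\Sigma_{k+1}-E}\Big).
\]
\item\label{main_b} If $d\leq2,$ then
\[
    \Nc(E)\leq C\prod_{k=2}^N(\Sigma_k-E)^{\frac d2-q}\int_{\{W>c(\Sigma_k-E)\}}W^q.
\]
\end{enumerate}
\end{theorem}

Integration in $E$ removes both the logarithms and the higher thresholds. The outcome is an $N$-body Lieb--Thirring inequality with no hypothesis on the spectra or resonances of the subsystems.

\begin{corollary}\label{lt_corollary}
Let $p=(N-1)\gamma,$ where $\gamma>\frac12$ if $d=1$ and $\gamma>0$ if $d\geq2.$ Then
\[
    \Tr(\Sigma_2-H)_+^p\leq C\Big(\int_{\R^d}W^{\frac d2+\gamma}\Big)^{N-1},
\]
where $C$ depends only on $p,$ $d,$ $N$ and the masses.
\end{corollary}

Letting $E\uparrow\Sigma_2$ instead gives an $N$-body Cwikel--Lieb--Rozenblum inequality.

\begin{corollary}\label{clr_corollary}
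Let $d\geq3$ and $\Sigma_2<\Sigma_3.$ Then
\[
    \Nc(\Sigma_2)\leq C\Big(\int_{\R^d}W^{\frac d2}\Big)\Big(\int_{\R^d}W^{\frac d2}\Big(1+\log_+\frac{W}{\Sigma_3-\Sigma_2}\Big)\Big)^{N-2},
\]
where $C$ depends only on $d,$ $N$ and the masses.
\end{corollary}

For $N=2$ the corollaries reduce to \eqref{one_body}. For $N\geq3$ the bounds can be tested in three regimes.
\begin{itemize}
\item For three resonant particles in $\R^3,$ the number $\Nc(-\tau)$ is asymptotic to a positive multiple of $|\log\tau|$ as $\tau\downarrow0$ \cite{Sobolev}. Hence the logarithm in Theorem \ref{main_theorem}.\eqref{main_a} cannot be omitted, and Corollary \ref{lt_corollary} is false for $p=0.$
\item For Coulomb systems in $\R^3$ with $\Sigma_2<\Sigma_3,$ the theorem gives $\Nc(\Sigma_2-\tau)=O(\tau^{-3/2}),$ the order of the hydrogen series.
\item If the kinetic energy is multiplied by $\hbar^2,$ all the bounds are multiplied by $\hbar^{-n}.$ For $d\geq3$ the next theorem shows that this is the true order.
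\end{itemize}
We do not try to optimise the constants, nor the number of logarithmic factors when $N\geq4.$

Write $H_\hbar=-\hbar^2\Delta_X+V,$ and let $\Sigma_k(\hbar)$ be its thresholds. The classical thresholds $\sigma_k$ are defined in the same way with the kinetic energy omitted. Let $G$ be the group of permutations of identical particles, and set
\[
    L^{\rm cl}_{p,n}=\frac{\Gamma(p+1)}{(4\pi)^{\frac n2}\Gamma(p+1+\frac n2)}.
\]

\begin{theorem}\label{weyl_theorem}
Let $d\geq3$ and $N\geq3,$ and let $W$ be bounded and tend to zero at infinity. Suppose that either
\begin{enumerate}[{\rm (i)}]
\item\label{weyl_a} $p>0$ and $W\in L_{\frac d2+\frac p{N-1}}(\R^d),$ or
\item\label{weyl_b} $p=0,$ $W\in L_{\frac d2}(\R^d)$ and $\sigma_2<\sigma_3.$
\end{enumerate}
Then
\[
    \lim_{\hbar\downarrow0}\hbar^n\,\Tr(\Sigma_2(\hbar)-H_\hbar)_+^p=\frac{L^{\rm cl}_{p,n}}{|G|}\int_X(\sigma_2-V)_+^{p+\frac n2}<\infty.
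\]
For $p=0$ the trace is the number of eigenvalues below $\Sigma_2(\hbar).$
\end{theorem}

\begin{remark}
The condition $\sigma_2<\sigma_3$ holds whenever the $V_{ij}:\R^d\to(-\infty,\infty]$ are continuous, tend to zero at infinity and are negative at large distances. Indeed, among the partitions into at least three clusters with classical energy $\sigma_3,$ take one with the most clusters. Its energy is attained, since an unbounded minimising sequence would produce a finer such partition. Placing two of its clusters at a large finite distance lowers the energy strictly. Thus part \eqref{weyl_b} applies to Lennard-Jones clusters of every size.
\end{remark}

The qualitative theory of $\Nc(\Sigma_2)$ is well developed. Finiteness for short-range potentials when $\Sigma_2<\Sigma_3$ is classical; see Zhislin \cite{Zhislin} and Sigal \cite{Sigal82}. For finiteness in the presence of virtual levels, see \cite{VZ,Gridnev,BBV}. The closest quantitative work is that of Klaus and Simon \cite{KS}. They introduced a Birman--Schwinger kernel for systems with a two-cluster threshold, and used it to control the number of eigenvalues as $\hbar\to0.$ The many-body Birman--Schwinger principle was developed further by Sigal \cite{Sigal83}. The classical limit in Theorem \ref{weyl_theorem}.\eqref{weyl_b} therefore goes back to \cite{KS}. The point of our version is that it holds for every $N$ and every choice of statistics, without smoothness, and under the $L_{d/2}$ condition of the two-body theory. We know of no earlier bounds like Corollaries \ref{lt_corollary} and \ref{clr_corollary}, with constants independent of the potentials, even for $N=3.$

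The analytic input of the proof is Cwikel's estimate with matrix coefficients, due to Hundertmark \cite{Hundertmark}. Viewing some of the variables as coefficients of an operator-valued potential is an idea of Laptev and Weidl \cite{LW}. We apply the estimate to the relative position of two clusters, and then repeat the argument inside the clusters. The clusters are separated by partitions of unity, as in \cite{Simon,Sigal82}. To obtain constants independent of $W,$ we do not build these partitions from the distances $|x_i-x_j|.$ We use instead the radius at which $W$ becomes significant around the point $x_i-x_j.$ Such a radius is familiar from the one-body theory \cite{Rozenblum,Fefferman,Shen}.

\section{Notations and conventions}\label{notation_section}

We give $(\R^d)^N$ the inner product $2\sum_im_i\,x_i\cdot y_i,$ whose Laplacian is $\sum_i(2m_i)^{-1}\Delta_{x_i}.$ Gradients and Lebesgue measures on its subspaces refer to this inner product. The letters $C$ and $c\leq1$ denote positive constants, not always the same, which depend only on $d,$ $q,$ $N$ and the masses unless we say otherwise. An upper bound containing an infinite factor is regarded as void.

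Let $a$ be a partition of $\{1,\ldots,N\}$ into $\#a$ clusters. We write $ij\in a$ if $i<j$ lie in one cluster. We write $b<a$ if $b$ is a proper refinement of $a,$ and $b\prec a$ if moreover $\#b=\#a+1.$ The notation $ij\in a\setminus b$ means that $ij\in a$ and $ij\notin b.$ Set
\[
    X^a=\Big\{x:\ \sum_{i\in I}m_ix_i=0\text{ for every cluster }I\text{ of }a\Big\},\qquad V^a(x)=\sum_{ij\in a}V_{ij}(x_i-x_j).
\]

The particles are divided into species, and $G$ is the group of permutations preserving each species. With the convention $V_{ji}(z)=V_{ij}(-z),$ we require $m_{\pi(i)}=m_i$ and $V_{\pi(i)\pi(j)}=V_{ij}$ for $\pi\in G.$ The statistics are given by a character $\omega:G\to\{\pm1\}.$ For distinguishable particles $G$ is trivial. Let $G_a$ be the subgroup of $G$ mapping every cluster of $a$ to itself, and let
\[
    \Hc^a=\{\psi\in L_2(X^a):\ \psi(\pi x)=\omega(\pi)\psi(x)\text{ for }\pi\in G_a\}.
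\]
By \eqref{assumption} and the Sobolev inequality, $W$ is infinitesimally form bounded with respect to $-\Delta.$ Hence the form
\[
    \hf_a[\psi]=\int_{X^a}|\nabla\psi|^2+V^a|\psi|^2,\qquad
    \Qc_a=\Big\{\psi\in\Hc^a\cap H^1(X^a):\ \sum_{ij\in a}\int|V_{ij}||\psi|^2<\infty\Big\},
\]
is closed and bounded below. Let $H^a$ be the corresponding operator on $\Hc^a.$ If $\#a=N,$ then $\Hc^a=\mathbb{C}$ and $H^a=0.$ For the partition $o$ with one cluster we write $X,$ $\Hc$ and $H.$ The thresholds are
\[
    \Sigma_k=\min_{\#a\geq k}\inf\mathrm{spec}(H^a),\qquad \sigma_k=\min_{\#a\geq k}\operatorname*{ess\,inf}_{X^a}V^a,\qquad 2\leq k\leq N.
\]
From now on we fix $E\leq\Sigma_2$ and write
\[
    g_k=\Sigma_k-E,\qquad 0\leq g_2\leq\cdots\leq g_N<g_{N+1}=\infty.
\]

Let $b<a.$ The space $Y=X^a\ominus X^b$ consists of the vectors of $X^a$ which are constant on each cluster of $b,$ and $G_b$ acts trivially on it. Define $\Qc_{ab}\supset\Qc_a$ in the same way as $\Qc_a,$ but with the symmetry condition imposed only for $\pi\in G_b.$ For $\varphi\in\Qc_{ab}$ we have
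\begin{equation}\label{splitting}
    \hf_a[\varphi]=\int_Y\hf_b[\varphi(\cdot+y)]\,dy+\|\nabla_Y\varphi\|^2+\sum_{ij\in a\setminus b}\int V_{ij}(x_i-x_j)|\varphi|^2.
\end{equation}
If $i$ and $j$ lie in different clusters of $b,$ of masses $m'$ and $m'',$ and $ij\in a,$ then $y\mapsto y_i-y_j$ is $\kappa^{1/2}$ times a coisometry of $Y$ onto $\R^d.$ Here $\kappa=\frac1{2m'}+\frac1{2m''}\geq(\sum_im_i)^{-1}.$ Fix
\[
    \alpha=\Big(2N^2\sum_im_i\Big)^{-1}.
\]
There are at most $N^2/2$ pairs. So if $U\geq0$ satisfies the form inequality $U\leq-\alpha\Delta+\beta$ on $\R^d,$ then
\begin{equation}\label{intercluster_bound}
    \sum_{ij\in a\setminus b}\int U(x_i-x_j)|\varphi|^2\leq\frac14\|\nabla_Y\varphi\|^2+\frac{N^2\beta}{2}\|\varphi\|^2,\qquad\varphi\in H^1(Y;L_2(X^b)).
\end{equation}

We denote by $\Qc_a(\Omega)$ and $\Qc_{ab}(\Omega)$ the subspaces of functions vanishing almost everywhere outside $\Omega.$ For a function or constant $F$ we write $(\hf_a-F)[\psi]=\hf_a[\psi]-\int F|\psi|^2.$ The index $\ind(\tf,\mathcal D)$ of a Hermitian form $\tf$ on a vector space $\mathcal D$ is the supremum of the dimensions of the subspaces on which $\tf$ is negative definite. A form of finite index $\nu$ is non-negative on a subspace of codimension $\nu.$ Consequently, for finitely many linear maps $T_j:\mathcal D\to\mathcal D_j,$
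\begin{equation}\label{subadditivity}
    \tf[\psi]\geq\sum_j\tf_j[T_j\psi]\ \text{ on }\mathcal D\quad\Longrightarrow\quad\ind(\tf,\mathcal D)\leq\sum_j\ind(\tf_j,\mathcal D_j).
\end{equation}
We use this together with the following form of the IMS localisation formula.

\begin{lemma}\label{ims_lemma}
Let $r>0,$ and let $\{f_j\}$ be a family of at most $C$ real Lipschitz functions on $X^a$ with $|\nabla f_j|\leq C.$ Suppose that $\max_jf_j\geq r$ on $\Omega.$ There are Lipschitz functions $0\leq\chi_j\leq1$ such that $\chi_j=0$ on $\{f_j\leq0\},$ $\sum_j\chi_j^2=1$ on $\Omega,$ and
\[
    \hf_a[\psi]=\sum_j(\hf_a-e)[\chi_j\psi]\quad\text{for }\psi\in\Qc_a(\Omega),\qquad e:=\sum_j|\nabla\chi_j|^2\leq Cr^{-2}.
\]
If $\pi\in G_a$ permutes the family and fixes $f_j,$ then it fixes $\chi_j.$
\end{lemma}
\begin{proof}
Put $u_j=\min\{1,(f_j)_+/r\}$ and $\chi_j=u_j/\max\{1,(\sum_lu_l^2)^{1/2}\}.$ The identity follows by expanding $\sum_j|\nabla(\chi_j\psi)|^2,$ because $\sum_j\chi_j\nabla\chi_j=0$ almost everywhere on $\Omega$ and $\nabla\psi=0$ almost everywhere outside $\Omega.$ The other assertions are clear from the definition.
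\end{proof}

Finally, we introduce three non-increasing functions of $t>0:$
\[
    J(t)=\int_{\{W>t\}}W^q,\qquad A(t)=t^{\frac d2-q}J(t),\qquad M(t)=\sum_{i=0}^\infty A(4^it).
\]
We set $M(\infty)=0.$ When $d\geq3$ the factor $t^{\frac d2-q}$ equals $1,$ also for $t=0.$

\section{A Cwikel-type estimate for one cluster splitting}

We need the following one-body bound. It is essential that the constant does not depend on the size of the matrices.

\begin{theorem}\label{matrix_theorem}
Let $\Phi$ be a measurable function on $\R^d$ with values in the non-negative $\nu\times\nu$ matrices. Let $t>0,$ or $t\geq0$ if $d\geq3.$ The number of negative eigenvalues of $-\Delta+t-\Phi$ on $L_2(\R^d;\mathbb{C}^\nu)$ is at most
\[
    C_{d,q}\,t^{\frac d2-q}\int_{\R^d}\Tr(\Phi(y)^q)\,dy.
\]
\end{theorem}

For $d\geq3$ this is Hundertmark's theorem \cite{Hundertmark}; see also \cite[Theorem 1.1]{FLS}. For $d\leq2$ it follows as in \cite{LT}. With $T=(t-\Delta)^{-1/2},$ the Birman--Schwinger principle and the Lieb--Thirring trace inequality bound the number of eigenvalues by
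\[
    \Tr((T\Phi T)^q)\leq\Tr(T^q\Phi^qT^q)=\int_{\R^d}\frac{d\xi}{(2\pi)^d(|\xi|^2+t)^q}\int_{\R^d}\Tr(\Phi(y)^q)\,dy.
\]

The interaction between two clusters depends on their internal coordinates as well as on their relative position. The internal coordinates only translate each pair potential, so they disappear on integration over the relative position. This gives the next lemma.

\begin{lemma}\label{channel_lemma}
Let $b\prec a,$ let $Y=X^a\ominus X^b,$ and let $\Omega\subset X^b$ be open. Let $t$ be as in Theorem \ref{matrix_theorem}, let $\beta>0,$ and let $U\geq0$ be a function on $\R^d$ with $U\leq-\alpha\Delta+\beta.$ Define
\[
    \tf[\varphi]=\int_Y(\hf_b-E)[\varphi(\cdot+y)]\,dy+\|\nabla_Y\varphi\|^2+t\|\varphi\|^2-\sum_{ij\in a\setminus b}\int U(x_i-x_j)|\varphi|^2.
\]
Then
\[
    \ind(\tf,\Qc_{ab}(\Omega+Y))\leq C\,\ind(\hf_b-E-N^2\beta,\Qc_b(\Omega))\;t^{\frac d2-q}\int_{\R^d}U^q.
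\]
\end{lemma}
\begin{proof}
The restriction of $\hf_b-E$ to $\Qc_b(\Omega)$ is closed. It is non-negative, since $\#b\geq2$ and $E\leq\Sigma_2.$ It therefore defines an operator $B\geq0$ on the closure of $\Qc_b(\Omega)$ in $L_2(X^b).$ Let $P=\one_{[0,N^2\beta)}(B)$ and $P^\perp=1-P.$ The rank $\nu$ of $P$ is the index on the right hand side, and we may assume that it is finite. We have $B\geq N^2\beta P^\perp.$

Let these projections act in the variable of $X^b,$ so that they commute with $\nabla_Y.$ Write $\Uc(x)=\sum_{ij\in a\setminus b}U(x_i-x_j).$ By \eqref{intercluster_bound},
\[
    \int\Uc|\varphi|^2\leq2\int\Uc|P\varphi|^2+2\int\Uc|P^\perp\varphi|^2
    \leq2\int\Uc|P\varphi|^2+\frac12\|\nabla_YP^\perp\varphi\|^2+N^2\beta\|P^\perp\varphi\|^2.
\]
Hence
\[
    \tf[\varphi]\geq\|\nabla_YP\varphi\|^2+t\|P\varphi\|^2-2\int\Uc|P\varphi|^2.
\]
Since $\dim Y=d,$ the right hand side is the form of $-\Delta+t-2\Phi$ on $L_2(\R^d;\mathbb{C}^\nu),$ where $\Phi(y)=P\,\Uc(\cdot+y)P.$

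The function $\varrho=\sum_{l=1}^\nu|e_l|^2$ is the same for every orthonormal basis $\{e_l\}$ of the range of $P,$ and $\int\varrho=\nu.$ For a given $y,$ choose a basis which diagonalises $\Phi(y).$ Jensen's inequality gives
\[
    \Tr(\Phi(y)^q)=\sum_{l=1}^\nu\Big(\int_{X^b}\Uc(x+y)|e_l(x)|^2\,dx\Big)^q\leq\int_{X^b}\Uc(x+y)^q\varrho(x)\,dx.
\]
For every $x\in X^b$ we have $\int_Y\Uc(x+y)^q\,dy\leq C\int U^q.$ Thus $\Phi(y)$ is defined for almost every $y,$ and $\int_Y\Tr(\Phi^q)\leq C\nu\int U^q.$ Theorem \ref{matrix_theorem} and \eqref{subadditivity} finish the proof.
\end{proof}

\section{Localisation adapted to the potential}

\subsection{Gauges and cluster radii}

We call a function $\ell:\R^d\to[0,\infty)$ a \emph{gauge} if it is even and $1$-Lipschitz. In Section \ref{weyl_section} we use the gauge $|z|.$ For Theorem \ref{main_theorem} we use
\[
    \ell_W(z)=\sup\Big\{r>0:\ r^{2q-d}\int_{\{|z'-z|<r\}}W(z')^q\,dz'\leq\eta\Big\}.
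\]

\begin{lemma}\label{gauge_lemma}
One can choose $\eta>0,$ depending only on $d,$ $q$ and $\alpha,$ so that the following hold.
\begin{enumerate}[{\rm (i)}]
\item\label{gauge_a} Either $\ell_W\equiv\infty,$ or $\ell_W$ is a gauge with $\inf\ell_W>0.$
\item\label{gauge_b} $W\one_{\{\ell_W>r\}}\leq-\alpha\Delta+\alpha r^{-2}$ for all $r>0.$
\item\label{gauge_c} $|\{\ell_W<r\}|\leq Cr^{2q}J(cr^{-2})$ for all $r>0.$
\end{enumerate}
\end{lemma}
\begin{proof}
The quantity in the definition of $\ell_W$ is non-decreasing in $r.$ It tends to zero with $r,$ uniformly in $z,$ because $W^q\leq1+W^q\one_{\{W>1\}}.$ Hence $\inf\ell_W>0.$ Inclusion of balls gives $\ell_W(z')\geq\ell_W(z)-|z-z'|,$ and $\ell_W$ is even since $W$ is. This proves \eqref{gauge_a}.

Tile $\R^d$ by cubes $Q$ of diameter $r.$ The H\"older and Sobolev inequalities give
\[
    \int_QW|u|^2\leq C_{d,q}\Big(r^{2q-d}\int_QW^q\Big)^{\frac1q}\int_Q\big(|\nabla u|^2+r^{-2}|u|^2\big).
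\]
If $Q$ meets $\{\ell_W>r\},$ then $r^{2q-d}\int_QW^q\leq\eta.$ Choose $\eta$ with $C_{d,q}\eta^{1/q}=\alpha$ and sum over these cubes to get \eqref{gauge_b}.

If $\ell_W(z)<r,$ then the integral of $W^q$ over the ball of radius $r$ about $z$ exceeds $\eta r^{d-2q}.$ For small $c,$ the set $\{W\leq cr^{-2}\}$ contributes at most $\frac12\eta r^{d-2q}.$ Therefore
\[
    \frac\eta2r^{d-2q}\one_{\{\ell_W<r\}}(z)\leq\int_{\{|z'-z|<r\}}\big(W^q\one_{\{W>cr^{-2}\}}\big)(z')\,dz'.
\]
Integration in $z$ gives \eqref{gauge_c}.
\end{proof}

If $\ell_W\equiv\infty,$ then $W\leq-\alpha\Delta$ by \eqref{gauge_b}. Then $H\geq0\geq E$ by \eqref{intercluster_bound}, and Theorem \ref{main_theorem} is trivial. We exclude this case whenever $\ell_W$ is used.

Fix a gauge $\ell$ and write $\ell_{ij}(x)=\ell(x_i-x_j).$ For $\#a=k<m\leq N$ and $b<a,$ define functions on $X^a$ by
\[
    D_{ab}=\min_{ij\in a\setminus b}\ell_{ij},\qquad R_a^{(m)}=\max_{b<a,\ \#b=m}D_{ab}.
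\]
We abbreviate $R_a=R_a^{(k+1)}$ and $S_a=R_a^{(k+2)},$ and put $R_a=0$ if $k=N.$ All these functions have Lipschitz constant at most $C.$ Since $\ell$ is even, $G_a$ fixes $R_a^{(m)}$ and permutes the functions $D_{ab},$ while $G_b$ fixes $D_{ab}.$ For $b<a$ we also regard $R_b$ as a function on $X^a$ which depends only on the component in $X^b.$

\begin{lemma}\label{geometry_lemma}
Let $\#a=k<N$ and $x\in X^a.$
\begin{enumerate}[{\rm (i)}]
\item\label{geometry_a} There is $b\prec a$ with $D_{ab}(x)=R_a(x)$ and $R_b(x)\leq R_a(x).$
\item\label{geometry_b} If $b,b'\prec a$ are distinct, then $\min\{D_{ab}(x),D_{ab'}(x)\}\leq S_a(x).$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma_a(r)$ be the graph on $\{1,\ldots,N\}$ whose edges are the pairs $ij\in a$ with $\ell_{ij}(x)\leq r.$ Then $D_{ab}(x)>r$ if and only if no edge joins different clusters of $b.$ Hence $R_a^{(m)}(x)>r$ if and only if $\Gamma_a(r)$ has at least $m$ components.

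On each cluster of $a$ choose a spanning tree of least total weight for the weights $\ell_{ij}(x).$ Delete from this forest an edge of largest weight $w.$ The components of what remains form a partition $b\prec a.$ We have $D_{ab}(x)=w,$ as otherwise the deleted edge could be replaced by a lighter one. The components of $\Gamma_a(w)$ and $\Gamma_b(w)$ are the clusters of $a$ and $b$ respectively. So $R_a(x)\leq w$ and $R_b(x)\leq w,$ and \eqref{geometry_a} follows.

If $D_{ab}(x)$ and $D_{ab'}(x)$ both exceed $r,$ the components of $\Gamma_a(r)$ refine both $b$ and $b'.$ There are then at least $k+2$ of them, so $S_a(x)>r.$ This proves \eqref{geometry_b}.
\end{proof}

\begin{lemma}\label{broken_lemma}
Let $\#a<m\leq N,$ and suppose that $W\one_{\{\ell>r\}}\leq-\alpha\Delta+\beta$ for some $r>0$ and $\beta\geq0.$ Then
\[
    (\hf_a-E)[\psi]\geq\big(g_m-C(\beta+r^{-2})\big)\|\psi\|^2,\qquad\psi\in\Qc_a(\{R_a^{(m)}\geq2r\}).
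\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{ims_lemma} to the functions $f_b=D_{ab}-r,$ where $b<a$ and $\#b=m.$ Then $\chi_b\psi\in\Qc_{ab}.$ Wherever $\chi_b\neq0,$ we have $V_{ij}\geq-W\one_{\{\ell>r\}}$ at $x_i-x_j$ for every $ij\in a\setminus b.$ By \eqref{splitting} and \eqref{intercluster_bound}, $\hf_a[\chi_b\psi]\geq(\Sigma_m-N^2\beta)\|\chi_b\psi\|^2.$ Now sum over $b.$
\end{proof}

\subsection{Reduction of the counting function}

For $\lambda\geq0$ and $0<s\leq\infty$ set
\[
    \nu_a(\lambda,s)=\ind\big(\hf_a-E-\lambda,\ \Qc_a(\{R_a<s\})\big).
\]
This is non-decreasing in $\lambda$ and $s.$ The number $\nu_a(\lambda,\infty)$ does not depend on the gauge, and $\Nc(E)=\nu_o(0,\infty).$ The first reduction uses the distance to the next threshold to make $s$ finite.

\begin{lemma}\label{far_lemma}
There is a constant $K_0\geq1$ such that, if $\ell=\ell_W,$ $\#a=k<N$ and $g=g_{k+1}>0,$ then
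\[
    \nu_a(g/2,\infty)\leq\nu_a\big(g,(K_0/g)^{\frac12}\big).
\]
\end{lemma}
\begin{proof}
Let $4r=(K_0/g)^{1/2},$ and apply Lemma \ref{ims_lemma} to $f_1=4r-R_a$ and $f_2=R_a-2r.$ By Lemmas \ref{gauge_lemma}.\eqref{gauge_b} and \ref{broken_lemma},
\[
    (\hf_a-E-\tfrac g2)[\psi]\geq(\hf_a-E-\tfrac g2-Cr^{-2})[\chi_1\psi]+(\tfrac g2-Cr^{-2})\|\chi_2\psi\|^2.
\]
For large $K_0$ we have $Cr^{-2}\leq\frac g2.$ As $\chi_1\psi\in\Qc_a(\{R_a<4r\}),$ the claim follows from \eqref{subadditivity}.
\end{proof}

The second reduction splits one cluster at each dyadic value of $R_a.$ The sum over these values is the source of the logarithm in Theorem \ref{main_theorem}.

\begin{lemma}\label{dyadic_lemma}
Let $\ell=\ell_W,$ $\#a<N$ and $K\geq1.$ There are constants $C$ and $K'\geq1,$ depending also on $K,$ such that for all $r>0$
\begin{equation}\label{dyadic_bound}
    \nu_a(Kr^{-2},r)\leq CM(cr^{-2})\max_{b\prec a}\,\sup_{\rho>0}\nu_b(K'\rho^{-2},\rho).
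\end{equation}
If $\#a=N-1,$ then moreover
\begin{equation}\label{pair_bound}
    \nu_a(Kr^{-2},r)\leq CA(cr^{-2}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\zeta(t)=\cos(\frac\pi2\log_2\frac t4)$ for $2<t<8,$ and $\zeta(t)=0$ otherwise. Then $\sum_{i\in\mathbb{Z}}\zeta(2^it)^2=1$ for $t>0.$ Localise $\psi\in\Qc_a(\{R_a<r\})$ with the functions $\zeta(R_a/\rho),$ where $\rho=2^{-i}r.$ Only $i\geq0$ occur, and only finitely many of them because $R_a\geq\inf\ell_W>0.$ The localisation error is at most $CR_a^{-2}.$ By \eqref{subadditivity},
\begin{equation}\label{sum_over_shells}
    \nu_a(Kr^{-2},r)\leq\sum_{\rho=2^{-i}r,\ i\geq0}\ind\big(\hf_a-E-(K+C)\rho^{-2},\ \Qc_a(\{2\rho<R_a<8\rho\})\big).
\end{equation}

Fix $\rho,$ and for $b\prec a$ put
\[
    f_b=\min\{D_{ab}-\rho,\ 9\rho-D_{ab},\ 9\rho-R_b\}.
\]
By Lemma \ref{geometry_lemma}.\eqref{geometry_a}, $\max_bf_b\geq\rho$ on $\{2\rho<R_a<8\rho\}.$ Lemma \ref{ims_lemma} splits a function supported there into pieces $\varphi_b\in\Qc_{ab},$ with a further error $C\rho^{-2}.$ Wherever $\varphi_b\neq0,$ we have $R_b<9\rho,$ all pairs $ij\in a\setminus b$ satisfy $\ell_{ij}>\rho,$ and at least one of them satisfies $\ell_{ij}<9\rho.$ Since $W\leq W\one_{\{W>\rho^{-2}\}}+\rho^{-2},$ it follows from \eqref{splitting} that
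\[
    (\hf_a-E-(K+C)\rho^{-2})[\varphi_b]\geq\tf[\varphi_b],
\]
where $\tf$ is the form of Lemma \ref{channel_lemma} with
\[
    t=\rho^{-2},\qquad U=W\one_{\{\ell>\rho,\ W>\rho^{-2}\}}+K_1\rho^{-2}\one_{\{\ell<9\rho\}},\qquad K_1=K+C+N^2.
\]
By Lemma \ref{gauge_lemma}, $U\leq-\alpha\Delta+(\alpha+K_1)\rho^{-2}$ and $\int U^q\leq CK_1^qJ(c\rho^{-2}).$ Apply Lemma \ref{channel_lemma} with $\Omega=\{R_b<9\rho\}.$ It shows that the summand in \eqref{sum_over_shells} is at most
\[
    CK_1^qA(c\rho^{-2})\sum_{b\prec a}\nu_b\big(N^2(\alpha+K_1)\rho^{-2},9\rho\big).
\]
Summing over $\rho$ gives \eqref{dyadic_bound} with $K'=81N^2(\alpha+K_1).$

If $\#a=N-1,$ there is just one pair $ij\in a,$ and $R_a=\ell_{ij}.$ The only $b\prec a$ has $\dim\Hc^b=1.$ On $\Qc_a(\{R_a<r\})$ we have $\hf_a-E-Kr^{-2}\geq\tf,$ where now
\[
    t=r^{-2},\qquad U=W\one_{\{W>r^{-2}\}}+(K+2)r^{-2}\one_{\{\ell<r\}}.
\]
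This $U$ satisfies $U\leq-\alpha\Delta+\beta$ for some $\beta,$ and the index on the right in Lemma \ref{channel_lemma} is at most $1$ for every $\beta.$ That lemma and Lemma \ref{gauge_lemma}.\eqref{gauge_c} give \eqref{pair_bound}.
\end{proof}

The third reduction treats all large values of $R_a$ together, provided that a second splitting costs enough energy. A conical partition of unity would produce an error of order $R_a^{-2},$ and with it another logarithm. Following an idea of Vugalter and Zhislin \cite{VZ}, we move most of the error into the region where there is energy to spare.

\begin{lemma}\label{outer_lemma}
There is a constant $\delta>0$ with the following property. Let $\ell$ be any gauge and let $\#a=k\leq N-2.$ Let $L>0,$ $0<s\leq\infty$ and $\beta,\lambda\geq0,$ with $\lambda>0$ if $d\leq2.$ Suppose that
\[
    W\one_{\{\ell>L\}}\leq-\alpha\Delta+\beta,\qquad\beta+\lambda+L^{-2}\leq\delta g_{k+2}.
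\]
Then
\[
    \nu_a(\lambda,s)\leq\nu_a(\lambda+CL^{-2},16L)+C\lambda^{\frac d2-q}\,\mathcal{I}\,\max_{b\prec a}\nu_b(g_{k+2}/2,\infty),
\]
where
\[
    \mathcal I=\int_{\{\ell>L,\ W>\lambda\}}W^q+\int_{\{L<\ell<s\}}(\lambda+L^2\ell^{-4})^q.
\]
\end{lemma}
\begin{proof}
Write $R=R_a,$ $S=S_a$ and $\hf=\hf_a-E-\lambda,$ and let $\psi\in\Qc_a(\{R<s\}).$ Apply Lemma \ref{ims_lemma} to $f_1=16L-R$ and $f_2=R-8L,$ with $r=4L.$ The cutoffs constructed there are constant on $\{R\geq16L\}.$ So the error is at most $CL^{-2},$ and also at most $CL^2R^{-4}.$ With $\psi_j=\chi_j\psi$ we get
\begin{equation}\label{first_cut}
    \hf[\psi]\geq(\hf-CL^{-2})[\psi_1]+(\hf-CL^2R^{-4})[\psi_2].
\end{equation}
The first term accounts for $\nu_a(\lambda+CL^{-2},16L).$ The function $\psi_2$ vanishes outside $\{8L<R<s\}.$

Define $G_a$-invariant Lipschitz functions
\[
    u=\min\Big\{1,\frac{4(S-2L)_+}{\max\{R,8L\}}\Big\},\qquad\theta=\frac\pi2u^2.
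\]
We have $u^2\leq\sin\theta,$ and $|\nabla u|\leq C/R$ on $\{R>8L\}.$ On that set, therefore,
\[
    |\nabla\theta|^2\leq Cu^2R^{-2}\leq C(L^{-2}u^4+L^2R^{-4})\leq C(L^{-2}\sin^2\theta+L^2R^{-4}),
\]
and also $L^2R^{-4}\leq L^{-2}.$ The IMS formula for the pair $\sin\theta,\cos\theta$ has error $|\nabla\theta|^2.$ It shows that the last term of \eqref{first_cut} is at least
\begin{equation}\label{second_cut}
    (\hf-CL^{-2})[\psi_2\sin\theta]+(\hf-CL^2R^{-4})[\psi_2\cos\theta].
\end{equation}
The function $\psi_2\sin\theta$ vanishes outside $\{S>2L\}.$ By Lemma \ref{broken_lemma} with $m=k+2,$ the first term of \eqref{second_cut} is non-negative if $\delta$ is small.

Wherever $\psi_2\cos\theta\neq0,$ we have $S<2L+R/4<R/2.$ So this function vanishes outside the union of the $G_b$-invariant sets
\[
    O_b=\{R>8L,\ S<R/2,\ D_{ab}=R\},\qquad b\prec a.
\]
Let $b\neq b'.$ By Lemma \ref{geometry_lemma}.\eqref{geometry_b}, the Lipschitz function $D_{ab}-D_{ab'}$ is greater than $4L$ on $O_b$ and less than $-4L$ on $O_{b'}.$ Hence these sets are at a positive distance from each other. The functions $\varphi_b=\one_{O_b}\psi_2\cos\theta$ thus belong to $\Qc_{ab},$ and the second term of \eqref{second_cut} equals $\sum_b(\hf-CL^2R^{-4})[\varphi_b].$

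Wherever $\varphi_b\neq0,$ all pairs $ij\in a\setminus b$ satisfy $\ell_{ij}>L,$ and one of them satisfies $\ell_{ij}=R<s.$ Since $W\leq W\one_{\{W>\lambda\}}+\lambda,$ we obtain $(\hf-CL^2R^{-4})[\varphi_b]\geq\tf[\varphi_b],$ where $\tf$ is the form of Lemma \ref{channel_lemma} with
\[
    t=\lambda,\qquad U=W\one_{\{\ell>L,\ W>\lambda\}}+C(\lambda+L^2\ell^{-4})\one_{\{L<\ell<s\}}.
\]
Here $\int U^q\leq C\mathcal I,$ and $U\leq-\alpha\Delta+\beta'$ with $\beta'=\beta+C(\lambda+L^{-2}).$ For small $\delta$ we have $N^2\beta'\leq g_{k+2}/2.$ Lemma \ref{channel_lemma} with $\Omega=X^b$ and \eqref{subadditivity} complete the proof.
\end{proof}

\section{Eigenvalue estimates}

We combine the three reductions by induction on the number of clusters. Set
\[
    \Pi_k(c)=\prod_{j=k+1}^N\big(A(cg_j)+M(cg_{j+1})\big),\qquad \Pi_N(c)=1.
\]
This is non-increasing in $c,$ so $c$ may be decreased at each step.

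\begin{proposition}\label{induction_proposition}
Let $\ell=\ell_W,$ $\#a=k$ and $g_{k+1}>0.$ For every $K\geq1$ there are constants $C$ and $c,$ depending also on $K,$ such that
\begin{equation}\label{induction_a}
    \nu_a(Kr^{-2},r)\leq C\Pi_k(c),\qquad r>0.
\end{equation}
If $k<N,$ then also
\begin{equation}\label{induction_b}
    \nu_a(g_{k+1}/2,\infty)\leq C\Pi_k(c).
\end{equation}
\end{proposition}
\begin{proof}
For $k=N$ we have $\nu_a\leq\dim\Hc^a=1.$ Let $k<N,$ and suppose that the proposition holds for partitions with $k+1$ clusters. It applies to them, since $g_{k+2}\geq g_{k+1}>0.$ We first prove \eqref{induction_a}, for every $K,$ under the restriction
\begin{equation}\label{restriction}
    Kr^{-2}\geq g_{k+1}/2.
\end{equation}

If $k=N-1,$ this follows from \eqref{pair_bound}. Let $k\leq N-2,$ and define $L$ by
\[
    (\alpha+K+1)L^{-2}=\delta g_{k+2}.
\]
By \eqref{dyadic_bound} and the inductive hypothesis, for every $K_2\geq1$ we have
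\begin{equation}\label{inner_bound}
    \nu_a(K_2\rho^{-2},\rho)\leq CM(cg_{k+2})\Pi_{k+1}(c),\qquad0<\rho\leq16L,
\end{equation}
with constants depending on $K$ and $K_2.$ This settles the case $r\leq16L.$

Let $r>16L.$ By Lemma \ref{gauge_lemma}.\eqref{gauge_b}, Lemma \ref{outer_lemma} applies with $\beta=\alpha L^{-2},$ $\lambda=Kr^{-2}$ and $s=r.$ Its first term is at most $\nu_a((K+C)L^{-2},16L),$ which is covered by \eqref{inner_bound}. In its second term, $\nu_b(g_{k+2}/2,\infty)\leq C\Pi_{k+1}(c)$ by the inductive hypothesis. To estimate $\mathcal I,$ note that Lemma \ref{gauge_lemma}.\eqref{gauge_c} gives
\[
    |\{\ell<\min\{\rho,r\}\}|\leq C\rho^{2q}J(cr^{-2}),\qquad\rho>0.
\]
Using this for $\rho=r$ and for $\rho=2^{i+1}L,$ we find that
\[
    \mathcal I\leq CJ(cr^{-2})\Big(1+\lambda^qr^{2q}+\sum_{i=0}^\infty\frac{L^{2q}(2^{i+1}L)^{2q}}{(2^iL)^{4q}}\Big)\leq CJ(cr^{-2}).
\]
Thus $\lambda^{\frac d2-q}\mathcal I\leq CA(cr^{-2}).$ By \eqref{restriction} this is at most $CA(cg_{k+1})$ with a smaller $c.$ Altogether,
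\[
    \nu_a(Kr^{-2},r)\leq C\big(M(cg_{k+2})+A(cg_{k+1})\big)\Pi_{k+1}(c)=C\Pi_k(c).
\]

We have proved \eqref{induction_a} under \eqref{restriction}. Taking $K=K_0$ and $r=(K_0/g_{k+1})^{1/2},$ we obtain \eqref{induction_b} from Lemma \ref{far_lemma}. Finally, if \eqref{restriction} fails, then $\nu_a(Kr^{-2},r)\leq\nu_a(g_{k+1}/2,\infty),$ and \eqref{induction_a} follows from \eqref{induction_b}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
Since $g_2>0,$ we may take $a=o$ in \eqref{induction_b}. This gives
\begin{equation}\label{product_bound}
    \Nc(E)\leq C\prod_{k=2}^N\big(A(cg_k)+M(cg_{k+1})\big).
\end{equation}
If $d\geq3,$ then
\[
    M(t)=\int_{\R^d}W^{\frac d2}\,\#\{i\geq0:\ 4^it<W\}\leq\int_{\{W>t\}}W^{\frac d2}\Big(1+\log_4\frac Wt\Big).
\]
As $g_{k+1}\geq g_k,$ part \eqref{main_a} follows. If $d\leq2,$ then $A(4^it)\leq4^{i(\frac d2-q)}A(t)$ with $q>\frac d2.$ Hence $M(cg_{k+1})\leq CA(cg_k),$ and part \eqref{main_b} follows.
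\end{proof}

\begin{proof}[Proof of Corollary \ref{lt_corollary}]
We may assume that $W\in L_{\frac d2+\gamma}(\R^d).$ If $d\leq2,$ choose $q\in(1,\frac d2+\gamma).$ In every dimension we then have $q<\frac d2+\gamma,$ and \eqref{assumption} holds. For $E=\Sigma_2-\tau$ all the $g_k$ are at least $\tau,$ so \eqref{product_bound} gives
\begin{equation}\label{majorant}
    \Nc(\Sigma_2-\tau)\leq CM(c\tau)^{N-1},\qquad\tau>0.
\end{equation}
Let $\|\cdot\|_*$ be the norm of $L_{N-1}((0,\infty),\tau^{p-1}d\tau),$ and let the constants depend on $p.$ Minkowski's inequality gives
\[
    \|M(c\,\cdot)\|_*\leq\sum_{i=0}^\infty(4^ic)^{-\gamma}\|A\|_*
    \leq C\int_{\R^d}W(z)^q\big\|\tau^{\frac d2-q}\one_{\{\tau<W(z)\}}\big\|_*\,dz=C\int_{\R^d}W^{\frac d2+\gamma}.
\]
It remains to use $\Tr(\Sigma_2-H)_+^p=p\int_0^\infty\Nc(\Sigma_2-\tau)\tau^{p-1}\,d\tau.$
\end{proof}

\begin{proof}[Proof of Corollary \ref{clr_corollary}]
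In Theorem \ref{main_theorem}.\eqref{main_a}, the factor with $k=N$ contains no logarithm. In the other factors, $\Sigma_{k+1}-E\geq\Sigma_3-\Sigma_2.$ Extend all integrals to $\R^d$ and let $E\uparrow\Sigma_2.$
\end{proof}

\section{Semiclassical asymptotics}\label{weyl_section}

In this section $d\geq3,$ $N\geq3,$ and $W$ is bounded and tends to zero at infinity. We write $\Nc_\hbar$ for the counting function of $H_\hbar.$ The preceding results apply to $\hbar^{-2}H_\hbar,$ with $\hbar^{-2}W$ in place of $W.$ If all energies are also multiplied by $\hbar^{-2},$ the values of $A$ and $M$ are multiplied by $\hbar^{-d}.$

\subsection{Energies below the classical threshold}

\begin{lemma}\label{threshold_lemma}
For $2\leq k\leq N$ we have $\Sigma_k(\hbar)\to\sigma_k$ as $\hbar\downarrow0.$
\end{lemma}
\begin{proof}
Let $\#a<N$ and $v=\operatorname{ess\,inf}V^a.$ Clearly $H^a_\hbar\geq v.$ The function $V^a$ is locally integrable on the set where $x_i\neq x_j$ for all $ij\in a.$ Given $\varepsilon>0,$ choose a Lebesgue point $x$ in this set with $V^a(x)<v+\varepsilon.$ Its images under $G_a$ are distinct. Let $u$ be a sufficiently concentrated smooth bump at $x,$ and put $\psi=\sum_{\pi\in G_a}\omega(\pi)\,u\circ\pi.$ Then $0\neq\psi\in\Qc_a$ and $\int V^a|\psi|^2<(v+\varepsilon)\|\psi\|^2.$ Hence $\inf\mathrm{spec}(H^a_\hbar)<v+\varepsilon$ for small $\hbar.$
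\end{proof}

We use Weyl's law in the following form, due to Rozenblum \cite{Rozenblum} and, in this generality, to Frank \cite[Theorem 1]{Frank}. Let $F\subset\R^n$ be open, $n\geq3,$ and let $\Phi$ be locally integrable on $F$ with $\Phi_-\in L_{n/2}(F).$ Then the Dirichlet operator $-\hbar^2\Delta+\Phi$ on $F$ has $\hbar^{-n}(L^{\rm cl}_{0,n}\int_F\Phi_-^{n/2}+o(1))$ negative eigenvalues.

\begin{lemma}\label{local_weyl_lemma}
Let $\Phi$ be a real $G$-invariant function on $X$ which is locally integrable on $X_0=\{x:\ x_i\neq x_j\text{ for all }i<j\}.$ Suppose that $\Phi_-\in L_{n/2}(X).$ Then $-\hbar^2\Delta+\Phi$ has $\hbar^{-n}(I+o(1))$ negative eigenvalues on $\Hc,$ where
\[
    I=\frac{L^{\rm cl}_{0,n}}{|G|}\int_X\Phi_-^{\frac n2}.
\]
\end{lemma}
\begin{proof}
Let $F\subset X_0$ be the open set on which, within each species, the first coordinate of $x_i$ increases strictly with $i.$ Its images under $G$ are disjoint and cover $X$ up to a null set. Weyl's law on $F$ gives a negative definite subspace of dimension $\mu=\hbar^{-n}(I+o(1)).$ Its images under $G$ span a negative definite subspace of dimension $|G|\mu.$ This subspace meets $\Hc$ in dimension $\mu,$ and meets $\Hc^\perp$ in dimension $(|G|-1)\mu.$

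The operator $-\hbar^2\Delta+\Phi$ on $L_2(X)$ is reduced by $\Hc.$ By Weyl's law for $-\hbar^2\Delta-\Phi_-,$ it has at most $\hbar^{-n}(|G|I+o(1))$ negative eigenvalues in all. So the number on $\Hc$ lies between $\mu$ and $\mu+o(\hbar^{-n}).$
\end{proof}

From now on, $R$ denotes the function $R_o$ for the gauge $\ell(z)=|z|.$ The graph $\Gamma_o(R(x))$ in the proof of Lemma \ref{geometry_lemma} is connected, so $|x|\leq CR(x)$ on $X.$ By the definition of $R,$
\[
    V(x)\geq\sigma_2-N^2\sup_{|z|\geq R(x)}W(z)
\]
almost everywhere. Hence $(E-V)_+$ is bounded and has bounded support when $E<\sigma_2.$ Lemma \ref{local_weyl_lemma} gives
\begin{equation}\label{fixed_energy}
    \lim_{\hbar\downarrow0}\hbar^n\Nc_\hbar(E)=I(E):=\frac{L^{\rm cl}_{0,n}}{|G|}\int_X(E-V)_+^{\frac n2},\qquad E<\sigma_2.
\end{equation}

\subsection{Energies up to the threshold}

\begin{proof}[Proof of Theorem \ref{weyl_theorem}.\eqref{weyl_a}]
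The function $\Nc_\hbar$ is monotone and $I$ is continuous on $(-\infty,\sigma_2).$ By \eqref{fixed_energy} and Lemma \ref{threshold_lemma},
\[
    \hbar^n\Nc_\hbar(\Sigma_2(\hbar)-\tau)\to I(\sigma_2-\tau),\qquad\tau>0.
\]
By \eqref{majorant} applied to $\hbar^{-2}H_\hbar,$ the left hand side is at most $CM(c\tau)^{N-1}.$ This majorant does not depend on $\hbar,$ and the proof of Corollary \ref{lt_corollary} shows that it is integrable against $\tau^{p-1}d\tau.$ Dominated convergence gives
\[
    \hbar^n\,\Tr(\Sigma_2(\hbar)-H_\hbar)_+^p\to p\int_0^\infty I(\sigma_2-\tau)\tau^{p-1}\,d\tau=\frac{L^{\rm cl}_{p,n}}{|G|}\int_X(\sigma_2-V)_+^{p+\frac n2}<\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl_theorem}.\eqref{weyl_b}]
Since $\Sigma_2(\hbar)\geq\sigma_2,$ it follows from \eqref{fixed_energy} and monotone convergence that
\begin{equation}\label{lower_limit}
    \liminf_{\hbar\downarrow0}\hbar^n\Nc_\hbar(\Sigma_2(\hbar))\geq\frac{L^{\rm cl}_{0,n}}{|G|}\int_X(\sigma_2-V)_+^{\frac n2}.
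\end{equation}

For the upper bound, consider $\hbar^{-2}H_\hbar$ at the energy $E=\hbar^{-2}\Sigma_2(\hbar).$ By Lemma \ref{threshold_lemma}, $g_3\geq\frac12\hbar^{-2}(\sigma_3-\sigma_2)$ for small $\hbar.$ Also $W\neq0$ because $\sigma_2<0,$ so the gauge adapted to $\hbar^{-2}W$ is finite for small $\hbar.$ As $W$ is bounded and lies in $L_{d/2},$ the function $M$ is finite. Thus \eqref{induction_b} gives
\[
    \nu_b(g_3/2,\infty)\leq C_V\hbar^{-d(N-2)},\qquad\#b=2,
\]
where $C_V$ may depend on the potentials but not on $\hbar.$

Now apply Lemma \ref{outer_lemma} with
\[
    a=o,\qquad\ell(z)=|z|,\qquad\lambda=0,\qquad s=\infty,\qquad\beta=\hbar^{-2}\sup_{|z|>L}W(z).
\]
Its hypotheses hold when $L$ is large and $\hbar$ is small. Since $\int_{\{|z|>L\}}L^d|z|^{-2d}\,dz$ does not depend on $L,$ we obtain
\[
    \Nc_\hbar(\Sigma_2(\hbar))\leq\nu_o(CL^{-2},16L)+CC_V\hbar^{-d(N-2)}\Big(\hbar^{-d}\int_{\{|z|>L\}}W^{\frac d2}+1\Big).
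\]
The first term counts the eigenvalues of $H_\hbar,$ restricted to the bounded set $\{R<16L\},$ which lie below $\Sigma_2(\hbar)+C\hbar^2L^{-2}.$ For $\varepsilon>0$ and small $\hbar,$ it is at most the number of negative eigenvalues on $\Hc$ of
\[
    -\hbar^2\Delta-(\sigma_2+\varepsilon-V)_+\one_{\{R<16L\}}.
\]
Apply Lemma \ref{local_weyl_lemma} and let $\varepsilon\downarrow0.$ The result is
\[
    \limsup_{\hbar\downarrow0}\hbar^n\Nc_\hbar(\Sigma_2(\hbar))\leq\frac{L^{\rm cl}_{0,n}}{|G|}\int_{\{R<16L\}}(\sigma_2-V)_+^{\frac n2}+CC_V\int_{\{|z|>L\}}W^{\frac d2}.
\]
The right hand side is finite, and hence so is the integral in \eqref{lower_limit}. Letting $L\to\infty$ gives the matching upper bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBV} S.~Barth, A.~Bitter and S.~Vugalter, \emph{Decay properties of zero-energy resonances of multi-particle Schr\"odinger operators and why the Efimov effect does not exist for systems of $N\geq4$ particles}, arXiv:1910.04139.

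\bibitem{Cwikel} M.~Cwikel, \emph{Weak type estimates for singular values and the number of bound states of Schr\"odinger operators}, Ann. of Math. (2) \textbf{106} (1977), 93--100.

\bibitem{Fefferman} C.~L. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. (N.S.) \textbf{9} (1983), 129--206.

\bibitem{Frank} R.~L. Frank, \emph{Weyl's law under minimal assumptions}, arXiv:2202.00323.

\bibitem{FLS} R.~L. Frank, E.~H. Lieb and R.~Seiringer, \emph{Number of bound states of Schr\"odinger operators with matrix-valued potentials}, Lett. Math. Phys. \textbf{82} (2007), 107--116.

\bibitem{Gridnev} D.~K. Gridnev, \emph{Why there is no Efimov effect for four bosons and related results on the finiteness of the discrete spectrum}, arXiv:1210.5147.

\bibitem{Hundertmark} D.~Hundertmark, \emph{On the number of bound states for Schr\"odinger operators with operator-valued potentials}, Ark. Mat. \textbf{40} (2002), 73--87.

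\bibitem{HS} W.~Hunziker and I.~M. Sigal, \emph{The quantum $N$-body problem}, J. Math. Phys. \textbf{41} (2000), 3448--3510.

\bibitem{KS} M.~Klaus and B.~Simon, \emph{Coupling constant thresholds in nonrelativistic quantum mechanics. II. Two-cluster thresholds in $N$-body systems}, Comm. Math. Phys. \textbf{78} (1980), 153--168.

\bibitem{LW} A.~Laptev and T.~Weidl, \emph{Sharp Lieb--Thirring inequalities in high dimensions}, Acta Math. \textbf{184} (2000), 87--111.

\bibitem{Lieb} E.~H. Lieb, \emph{Bounds on the eigenvalues of the Laplace and Schroedinger operators}, Bull. Amer. Math. Soc. \textbf{82} (1976), 751--753.

\bibitem{LT} E.~H. Lieb and W.~E. Thirring, \emph{Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, Studies in Mathematical Physics, Princeton University Press, 1976, 269--303.

\bibitem{Rozenblum} G.~V. Rozenblum, \emph{Distribution of the discrete spectrum of singular differential operators}, Soviet Math. Dokl. \textbf{13} (1972), 245--249; Soviet Math. (Iz. VUZ) \textbf{20} (1976), 63--71.

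\bibitem{Shen} Z.~Shen, \emph{$L^p$ estimates for Schr\"odinger operators with certain potentials}, Ann. Inst. Fourier \textbf{45} (1995), 513--546.

\bibitem{Sigal82} I.~M. Sigal, \emph{Geometric methods in the quantum many-body problem. Nonexistence of very negative ions}, Comm. Math. Phys. \textbf{85} (1982), 309--324.

\bibitem{Sigal83} I.~M. Sigal, \emph{Geometric parametrices and the many-body Birman--Schwinger principle}, Duke Math. J. \textbf{50} (1983).

\bibitem{Simon} B.~Simon, \emph{Geometric methods in multiparticle quantum systems}, Comm. Math. Phys. \textbf{55} (1977), 259--274.

\bibitem{Sobolev} A.~V. Sobolev, \emph{The Efimov effect. Discrete spectrum asymptotics}, Comm. Math. Phys. \textbf{156} (1993), 101--126.

\bibitem{VZ} S.~A. Vugalter and G.~M. Zhislin, \emph{The symmetry and Efimov's effect in systems of three-quantum particles}, Comm. Math. Phys. \textbf{87} (1982), 89--103.

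\bibitem{Yafaev} D.~R. Yafaev, \emph{On the theory of the discrete spectrum of the three-particle Schr\"odinger operator}, Mat. Sb. \textbf{94} (1974), 567--593.

\bibitem{Zhislin} G.~M. Zhislin, \emph{Finiteness of the discrete spectrum in the quantum $n$-particle problem}, Teoret. Mat. Fiz. \textbf{21} (1974), 60--73.

\end{thebibliography}

\end{document}
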